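# Rational curves are dense on every projective K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational curves on any complex projective K3 surface are dense in the classical topology, as conjectured by Chen and Lewis. If the Picard number is not 20, the curves can be taken in multiples of any prescribed ample class. We also prove Beilinson's Hodge‑$\mathcal D$‑conjecture for $\mathrm{CH}^2(X,1)$ for every projective K3 surface and every abelian surface. The proofs combine a gluing theorem for trees of rational curves, uniform in the size of the tree, with Ratner's theorem.

## 1. Introduction

A *rational curve* is an integral curve of geometric genus zero. Topological terms refer to the classical topology, and $\rho$ denotes the Picard number.

Chen, Gounelas and Liedtke [CGL], following [MM, Ch, BT, BHT, LL], showed that every complex projective K3 surface contains infinitely many rational curves. Equivalently, these curves are Zariski dense. We treat three conjectures that go further.

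**Density.** Chen and Lewis conjectured that the rational curves are dense in the classical topology [CL1, Conjecture 1.2], [CL2, §1.1]. They proved this outside a meagre subset of each polarised moduli space, and for elliptic K3 surfaces with a non-torsion rational multisection [CL2]. We prove it in general, in a stronger form.

**Theorem A.** *Let $X$ be a complex projective K3 surface and $O_1,\dots,O_r\subset X$ non-empty open sets. Then some rational curve on $X$ meets every $O_i$.*

**Multiples of a polarisation.** Every polarised K3 surface $(X,H)$ is expected to contain infinitely many rational curves in multiples of $H$ [Hu, Conjecture 13.0.2]. This was known for $\rho=1$ [Ch, BHT, LL] and for a Zariski open set of quartics [Ni]. For $\rho\ge2$, the classes of the curves in [CGL] are not confined to a ray.

**Theorem B.** *Let $X$ be a complex projective K3 surface with $\rho(X)\le19$, let $H$ be ample, and let $O_1,\dots,O_r\subset X$ be non-empty open sets. For an infinite set of positive integers $m$ with bounded gaps, $|mH|$ contains a rational curve that has immersed normalisation and meets every $O_i$.*

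By the Lefschetz principle, this proves the conjecture in characteristic zero except for the countably many surfaces with $\rho=20$. We do not settle that case. Theorems A and C have no such exception.

**Regulators.** For a smooth projective surface $X$, classes in $\mathrm{CH}^2(X,1)$ are represented by sums $\sum(C_i,f_i)$ of curves with non-zero rational functions such that $\sum\operatorname{div}f_i=0$ on $X$. Up to a constant, the real regulator of such a cycle is the class in $H^{1,1}(X,\mathbb R)$ given on closed real $(1,1)$-forms by
$$\omega\longmapsto\sum_i\int_{C_i}\log|f_i|\;\omega .$$
Beilinson's Hodge‑$\mathcal D$‑conjecture asserts that these classes span. It fails for very general surfaces of degree at least 5 in $\mathbb P^3$, but it is expected for surfaces over $\overline{\mathbb Q}$. Chen and Lewis proved it for K3 and abelian surfaces outside a proper real-analytic subset of moduli [CL1].

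**Theorem C.** *For every complex projective K3 surface and every abelian surface $X$, the regulator*
$$\mathrm{CH}^2(X,1)\otimes\mathbb R\longrightarrow H^{1,1}(X,\mathbb R)$$
*is surjective. If $X$ is defined over $\overline{\mathbb Q}$, cycles defined over $\overline{\mathbb Q}$ suffice.*

In particular, the indecomposable quotient of $\mathrm{CH}^2(X,1)$ has rank at least $h^{1,1}(X)-\rho(X)$.

**Method.** Consider a tree of rational curves on a K3 surface $Y$, built from finitely many types of components. We show that it smooths on a nearby surface if its total period is zero and the period of each side of each edge is small and non-zero. The meaning of "nearby" and "small" does not depend on the tree (§2).

By Ratner's theorem, any projective $X$ with $\rho\le19$ is isomorphic, in many ways, to arbitrarily small deformations of one elliptic surface $Y$ (§§3–4). Each such isomorphism supplies long trees whose total period is almost zero. We join trees coming from several isomorphisms so that their classes add up to $mH$ (§5). The joining necks are very thin, and this determines the regulator asymptotically (§6).

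Several ideas come from earlier work. Chains of nodal fibres appear in [BL]. Ordering the components of a chain so that no partial sum stays algebraic is used in [CGL, Appendix A]. Opening infinitely many nodes in a supremum norm is inspired by Traizet [Tr]. The use of Ratner's theorem on period domains is due to Verbitsky [Ve]; see [SSV] for isotropic classes and [XZ] for a recent application to the Oka property. We use neither the results of [CGL] nor reduction modulo $p$. Standard facts on K3 surfaces are taken from [Hu].

## 2. Gluing along trees

Let $(Y_s)_{s\in S}$ be a holomorphic family of K3 surfaces over a ball with centre $o$, with holomorphically varying symplectic forms $\Omega_s$. Put $Y=Y_o$, identify the homology groups of the fibres, and write $p_s(c)=\int_c\Omega_s$. Two holomorphic curves *cross* at a point if they are immersed there with distinct tangent lines.

Let $\Delta_r=\{|x|<r\}$ and $A=\{1<|x|<2\}$. Let $\mathcal B$ and $\mathcal E$ be the Banach spaces of bounded holomorphic functions on $\Delta_2$ and on $A$. The *flux* of $\varphi\in\mathcal E$ is
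$$\operatorname{fl}(\varphi)=\oint_{|x|=3/2}\varphi\,dx .$$
In the Laurent splitting $\varphi=\varphi^++\varphi^-$, we have $\varphi^+\in\mathcal B$, while $\varphi^-$ is holomorphic on $|x|>1$ and vanishes at infinity. Both projections are bounded for the supremum norms.

A *chart* is a holomorphic family of open embeddings $\kappa_s:\Delta_4\times D\to Y_s$, for $s$ near $o$, with $\kappa_s^*\Omega_s=dy\wedge dx$. Here $D$ is a disc about $0$. Graphs of functions of $x$ are regarded as curves in $Y_s$ through $\kappa_s$.

A *piece* is a holomorphic immersion $f:\mathbb P^1\to Y$ with a finite non-empty set of *ports*. A port is a coordinate disc $\{|x|<4\}\subset\mathbb P^1$ together with a chart satisfying $\kappa_o(x,0)=f(x)$. The discs must have disjoint closures.

Ports can be centred at any finite set of points. Indeed, choose coordinates in which the branch of $f$ is $y=0$. Integrate the coefficient of $\Omega_s$ in $y$ to obtain Darboux coordinates, and rescale by $(x,y)\mapsto(\lambda x,y/\lambda)$.

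### Vertices

**Lemma 2.1.** *Let $f$ be a piece with set of ports $I$, and let $C^\circ$ be $\mathbb P^1$ minus the discs $\{|x|\le1\}$ of the ports. For $(s,\varphi)$ near $(o,0)$ in $S\times\mathcal E^I$, there are functions $\Psi_a(s,\varphi)\in\mathcal B$, $a\in I$, and a $C^1$ immersion $f_{s,\varphi}:C^\circ\to Y_s$ with the following properties.*

1. *Each $\Psi_a$ is a $C^1$ map with $\Psi_a(o,0)=0$, and $f_{s,\varphi}$ varies continuously in $C^1_{\rm loc}$.*
2. *On the annulus $A$ of the port $a$, the map $f_{s,\varphi}$ parametrises the graph of $\Psi_a(s,\varphi)+\varphi_a$. Closing each end by a disc in its chart gives a sphere of class $[f]$.*
3. *If $\sum_a\operatorname{fl}(\varphi_a)=p_s([f])$, then $f_{s,\varphi}$ is holomorphic for some complex structure on $C^\circ$.*

*Proof.* Contraction with $\Omega_o$ identifies the normal bundle of $f$ with the holomorphic cotangent bundle $T^*\mathbb P^1$. Using a partition of unity, choose a smooth family of maps $\exp_s$ from a neighbourhood of the zero section of $T^*\mathbb P^1$ to $Y_s$ such that:

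- $\exp_o$ equals $f$ on the zero section, and its vertical derivative induces the identification above;
- $\exp_s(y\,dx)=\kappa_s(x,y)$ over the disc $|x|\le3$ of each port.

Let $\chi$ be a cutoff function equal to $1$ on $|x|\le2$ and supported in $|x|<3$. Fix $0<\alpha<1$. For a small $(1,0)$-form $w$ of class $C^{1,\alpha}$ on $\mathbb P^1$, put
$$u=w+\sum_a\chi\,\varphi_a^-\,dx\quad\text{on }C^\circ .$$
Define a complex 2-form $E(s,\varphi,w)$ on $\mathbb P^1$ to be $(\exp_s\circ u)^*\Omega_s$ on $C^\circ$ and $dw$ on each disc $|x|<2$. The definitions agree on the annuli, where the first is $du=dw$.

The map $E$ is smooth with values in the $C^\alpha$ forms. Indeed, the nonlinear formula is needed only outside the discs $|x|<3/2$, where Cauchy's estimates control the derivatives of $\varphi_a^-$. We have $E(o,0,0)=0$. By Cartan's formula, the derivative in $w$ at this point is $w\mapsto dw=\bar\partial w$. On $\mathbb P^1$ this operator is injective, and its image consists of the forms of integral zero.

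Fix a smooth 2-form $\mu$ of integral $1$ supported away from the ports. The implicit function theorem solves
$$E(s,\varphi,w)=c\mu$$
for $w$ and $c\in\mathbb C$, as $C^1$ functions of $(s,\varphi)$ vanishing at $(o,0)$. The form $w$ is holomorphic on each disc $|x|<2$. Put $\Psi_a=w/dx-\varphi_a^+$ and $f_{s,\varphi}=\exp_s\circ u$. This map is a graph on the annuli and is $C^1$-close to $f$ elsewhere, so it is an immersion.

Let $\tilde u$ be obtained from $u$ by multiplying each $\varphi_a^-$ by a further cutoff, equal to $0$ near $|x|\le1$ and to $1$ on $|x|\ge3/2$. Then $\exp_s\circ\tilde u$ is a sphere of class $[f]$. Charts are contractible, so the choice of closing discs does not affect the class. This proves (1) and (2).

Stokes' theorem gives
$$c=\int_{\mathbb P^1}E=\int_{\mathbb P^1}(\exp_s\circ\tilde u)^*\Omega_s-\sum_a\oint_{|x|=3/2}\varphi_a^-\,dx=p_s([f])-\sum_a\operatorname{fl}(\varphi_a).$$
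Under the hypothesis of (3), therefore, $f_{s,\varphi}^*\Omega_s=0$. A real 2-plane in $\mathbb C^2$ on which $dy\wedge dx$ vanishes is a complex line. A $C^1$ immersed surface with complex tangent planes is an immersed complex curve, which proves (3). ∎

### Necks

The two charts in the next lemma need not be adapted to each other. This will allow us to join curves constructed in different ways.

**Lemma 2.2.** *Let $\kappa^1,\kappa^2$ be charts. Let $b_1^0,b_2^0\in\mathcal B$ have graphs that are relatively compact in the respective charts. Suppose these graphs cross in $Y$ at a point whose $x$-coordinates satisfy $|x_1^0|,|x_2^0|<1$.*

*Then there are holomorphic $\mathcal E$-valued maps $\Phi_1,\Phi_2$ of $(s,b_1,b_2,\tau)$, defined near $(o,b_1^0,b_2^0,0)$ and vanishing for $\tau=0$, such that*
$$\operatorname{fl}(\Phi_1)=\tau,\qquad\operatorname{fl}(\Phi_2)=-\tau .$$
*For $\tau\ne0$, the graphs of $b_i+\Phi_i$ over $A$ are the ends of an immersed holomorphic annulus in $Y_s$, called the neck, whose boundary circles correspond to $|x_i|=2$. Moreover:*

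1. *The neck consists of two halves, one in each chart. They meet along a circle lying in a ball contained in both charts.*
2. *The neck varies continuously with the parameters. As $\tau\to0$, its part between the circles $|x_i|=3/2$ has bounded area and modulus tending to infinity.*

*Proof.* Write $\lambda=(s,b_1,b_2)$ and $\lambda_0=(o,b_1^0,b_2^0)$. In the $i$-th chart replace $y_i$ by $y_i-b_i(x_i)$. This preserves $dy_i\wedge dx_i$. The resulting transition map $\Theta_\lambda$ is defined on a fixed neighbourhood of $(x_1^0,0)$ and is holomorphic in $\lambda$. Put $\Theta=\Theta_{\lambda_0}$.

We seek holomorphic maps $q_i=(u_i,v_i):\Delta_r\to\mathbb C^2$, with $v_i(0)=0$, such that
$$\Theta_\lambda\big((z,0)+q_1(w)\big)=(w,0)+q_2(z)\qquad\text{on }\{zw=t\}\subset\Delta_r^2. \tag{2.1}$$
For $(\lambda,t)=(\lambda_0,0)$ a solution is
$$q_1^0(w)=\Theta^{-1}(x_2^0+w,0),\qquad q_2^0(z)=\Theta(x_1^0+z,0).$$

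Work in the Banach algebra of series $\sum a_{ij}z^iw^j$ with norm $\sum|a_{ij}|r^{i+j}$. For small $r$, the difference of the two sides of (2.1) is a holomorphic function of $(\lambda,q_1,q_2)$ near this solution. Replacing $zw$ by $t$ is a bounded operator onto the series without mixed monomials, and it is holomorphic in $|t|<r^2$. Thus (2.1) is a holomorphic equation in fixed Banach spaces.

At $t=0$, its target consists of pairs of $\mathbb C^2$-valued functions on the two axes that agree at the origin. Its linearisation in $(q_1,q_2)$ is
$$\Big(d\Theta_{(x_1^0+z,0)}\,\dot q_1(0)-\dot q_2(z),\ \ d\Theta_{q_1^0(w)}\,\dot q_1(w)-\dot q_2(0)\Big).$$
This is an isomorphism. By transversality, the common value at the origin determines $\dot q_1(0),\dot q_2(0)\in\mathbb C\times0$ uniquely. The two entries then determine $\dot q_2$ and $\dot q_1$. Hence (2.1) has a solution holomorphic in $(\lambda,t)$. Transversality also gives $v_i'(0)\neq0$.

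For small $t\ne0$, define the first half of the neck in the modified coordinates by
$$x_1=z+u_1(t/z),\qquad y_1=v_1(t/z),\qquad |z|\ge|t|^{1/2},\quad|x_1|<2 .$$
Define the second half symmetrically. The halves fit together by (2.1). They are immersed because $v_i'$ does not vanish near $0$. Statements (1) and (2) follow from these formulas.

The function $x_1(z)$ is uniformly close to $z+x_1^0$, so it has a holomorphic inverse $z(x)$ near $\overline A$. Put $\Phi_1(x)=v_1(t/z(x))$, and define $\Phi_2$ likewise. These are holomorphic in $(\lambda,t)$ and vanish at $t=0$. Since $v_1\,du_1$ is exact,
$$\operatorname{fl}(\Phi_1)=\oint v_1(t/z)\,dz=2\pi i\,t\,v_1'(0).$$
We may therefore use $\tau=2\pi i\,t\,v_1'(0)$ as a parameter in place of $t$.

Finally, $y_1dx_1-y_2dx_2$ is exact near the crossing, and $w=t/z$ reverses the orientation of the middle circle. Hence $\operatorname{fl}(\Phi_2)=-\tau$. ∎

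Since $\Phi_i$ vanishes at $\tau=0$, Cauchy's estimates give, on a smaller neighbourhood,
$$\|\Phi_i\|+\|D_{(b_1,b_2)}\Phi_i\|\le K|\tau|,\qquad\|\partial_\tau\Phi_i\|\le K. \tag{2.2}$$

### Trees

A *junction* is a pair of ports whose branches cross at their centres. Lemma 2.2 applies to a junction with $b_1^0=b_2^0=0$.

Fix finitely many pieces and junctions. A *tree* will be a finite or infinite tree whose vertices are copies of these pieces and whose edges are copies of these junctions. Each port of each vertex is used by at most one edge. If an edge uses the port $a$, we call $a$ *joined* and write $\bar a$ for the other port of that edge. The remaining ports are *free*.

*Data* on a tree consist of a point $s\in S$, numbers $\tau_a=-\tau_{\bar a}$ at the joined ports, and functions $\varphi_a\in\mathcal E$ at the free ports. Their *size* is the supremum of $|s-o|$, the $|\tau_a|$ and the $\|\varphi_a\|$. Consider the following equations for functions $b_a\in\mathcal B$, one at each port:
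$$\begin{aligned}b_a&=\Psi_a\big(s,(\varphi_{a'})_{a'\text{ at }v}\big)&&\text{for each port $a$ of each vertex }v,\\ \varphi_a&=\Phi_a(s,b_a,b_{\bar a},\tau_a)&&\text{for each joined port }a.\end{aligned} \tag{2.3}$$
Here $\Phi_a$ is the map of Lemma 2.2 on the side of $a$, parametrised so that its flux is $\tau_a$.

**Proposition 2.3.** *There are $\varepsilon,r_0,K>0$, depending only on the pieces and junctions, with the following properties. For any tree and any data of size at most $\varepsilon$, the system (2.3) has a unique solution with $\sup\|b_a\|\le r_0$. Moreover:*

1. *$\sup\|b_a\|$ is at most $K$ times the size of the data.*
2. *Suppose two trees carry such data with the same $s$, and agree up to distance $d+1$ from a vertex $v$. Suppose their data differ by at most $\theta$ at the vertices within distance $d$ of $v$. Then their solutions differ at $v$ by at most $K(\theta+2^{-d})$. The value $d=\infty$ is allowed.*

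*Proof.* Substitute the second line of (2.3) into the first. There are finitely many maps $\Psi_a$, each Lipschitz near $(o,0)$ and vanishing there. Choose $r_0$ so that (2.2) holds for $\|b_a\|\le r_0$. For small $\varepsilon$, the right-hand side is then a self-map of the ball $\sup\|b_a\|\le r_0$ with Lipschitz constant at most $1/2$. Its values are bounded by a constant times the size. This gives existence, uniqueness and (1).

For (2), let $D_u$ be the largest difference between the two solutions at the ports of a vertex $u$. For $u$ within distance $d$ of $v$, the same estimates give
$$D_u\le K'\theta+\tfrac12\max_{\operatorname{dist}(u',u)\le1}D_{u'} .$$
Iterate this inequality, using $D_u\le2r_0$. ∎

**Assembly.** Suppose the tree is finite, $\varphi_a=0$ at the free ports, all $\tau_a$ are non-zero, and every vertex $v$ is *balanced*:
$$\sum_{a\text{ joined at }v}\tau_a=p_s([f_v]).$$
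Take the curves of Lemma 2.1, the necks of Lemma 2.2, and the graphs of $b_a$ over $\Delta_2$ at the free ports. By (2.3) they match along the annuli. They form a Riemann surface that is a connected sum of spheres along a tree. We obtain a holomorphic immersion $\mathbb P^1\to Y_s$.

Its class is $\sum_v[f_v]$. To see this, cut each neck along its middle circle and close both halves with a disc in the ball of Lemma 2.2(1). Then apply Lemma 2.1(2).

This assembly uses only that the parts lie in one surface and match along the annuli. In §5, different parts will come from different identifications of that surface with a fibre $Y_s$.

## 3. A model surface

From now until the proof of Theorem A, $X$ is a projective K3 surface with $\rho(X)\le19$ and symplectic form $\Omega$. Put
$$\Lambda=H^2(X,\mathbb Z),\qquad P=\langle\operatorname{Re}[\Omega],\operatorname{Im}[\Omega]\rangle_{\mathbb R},\qquad W=P^\perp=H^{1,1}(X,\mathbb R).$$
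The plane $P$ is not rational, so there are two cases.

- If $P\cap\Lambda=0$, put $V=\Lambda_{\mathbb Q}$ and $\mathbb F=\mathbb C$.
- If $P\cap\Lambda=\mathbb Zv\neq0$, rescale $\Omega$ so that $\operatorname{Im}[\Omega]=v$. Put $V=v^\perp\subset\Lambda_{\mathbb Q}$ and $\mathbb F=\mathbb R$.

In both cases $W\subset V_{\mathbb R}$ and $P\cap V=0$. Let $G=\mathrm{SO}(V_{\mathbb R})^0$, acting trivially on $V^\perp$, and let $\Gamma=G\cap\mathrm O(\Lambda)$. This is an arithmetic lattice in $G$. In the two cases the orbit $\mathcal D=G[\Omega]$ is, respectively,
$$\{s\in\Lambda_{\mathbb C}:s^2=0,\ s\cdot\bar s=[\Omega]\cdot[\bar\Omega]\}\qquad\text{or}\qquad\{\alpha+iv:\alpha\in V_{\mathbb R},\ \alpha^2=v^2\}.$$

Let $U$ be the hyperbolic plane. Primitive vectors of $\Lambda$ of a given square are equivalent under $\mathrm O(\Lambda)$, so $\Lambda\cap V$ contains $U\oplus U$. It therefore contains a primitive copy of
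$$M=U\oplus\langle-12\rangle .$$
A very general $o\in\mathcal D\cap M^\perp$ satisfies $o^\perp\cap\Lambda=M$. By surjectivity of the period map, there is a marked K3 surface $Y$ with period $o$. Thus $\operatorname{Pic}Y=M$.

Fix $g\in G$ with $g[\Omega]=o$. After changing the sign of the marking if necessary, $g$ maps the positive cone of $X$ to that of $Y$. Let $S$ be a small ball about $o$ in the cone $\{s\in\Lambda_{\mathbb C}:s^2=0\}$. The local Torelli theorem gives a marked family $(Y_s,\Omega_s)_{s\in S}$ with $Y_o=Y$ and $[\Omega_s]=s$. We will apply §2 to this family.

**Lemma 3.1.** *The surface $Y$ has two distinct elliptic fibrations, each with a section, irreducible fibres, Mordell–Weil group $\mathbb Z$, and at least one nodal fibre.*

*Proof.* Let $u\in M$ be isotropic with $u\cdot M=\mathbb Z$. It lies in a copy of $U$, whose complement has a generator $w_u$ of square $-12$. The vectors of square $-12$ in $u^\perp\cap12M^*$ are $\pm w_u+12\mathbb Zu$. So the pair $\pm w_u/12\in M^*/M\cong\mathbb Z/12$ depends only on $u$. Reflections in $(-2)$-classes act trivially on $M^*/M$, and hence preserve this invariant.

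Let $e,f,w$ be the standard basis of $M$, with $e\cdot f=1$ and $w^2=-12$. Put
$$e'=2e+3f+w,\qquad w'=12e+12f+5w .$$
Then $e'^2=e'\cdot w'=0$, $e'\cdot(e-f)=1$ and $w'^2=-12$. The invariants of $e$ and $e'$ are $\pm1$ and $\pm5$. Moving $e$ and $e'$ into the nef cone by signs and reflections therefore gives two distinct elliptic fibrations. Each has a divisor of fibre degree one, hence a section.

For either fibre class $u$, the lattice $u^\perp$ contains no $(-2)$-class. So all fibres are irreducible, and the Mordell–Weil group is $M/U\cong\mathbb Z$. If no fibre were nodal, all singular fibres would be cuspidal, and the $j$-invariant would be identically $0$. The Mordell–Weil group would then be a $\mathbb Z[e^{2\pi i/3}]$-module, which $\mathbb Z$ is not. ∎

**Lemma 3.2.** *Fix one of these fibrations. A holomorphic disc in $Y$ that is not contained in a fibre crosses some section. Consequently, every non-constant holomorphic disc in $Y$ crosses a smooth rational curve.*

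*Proof.* After shrinking, the disc is a local section over a disc $B$ of regular values. Write the fibres over $B$ as $\mathbb C/(\mathbb Z+\mathbb Z\omega(z))$. A local section $\sigma$ has real Betti coordinates $\beta=(\beta_1,\beta_2)$, defined by $\sigma=\beta_1+\beta_2\omega$. The identity
$$d\beta_1+\omega\,d\beta_2=(\sigma'-\beta_2\omega')\,dz$$
shows that at each point $d\beta$ is zero or invertible.

Let $\beta$ be the Betti map of a global non-torsion section $\Sigma$. The fibration has a nodal fibre, so it is not isotrivial. By Manin's theorem, a section of a non-isotrivial elliptic fibration with locally constant Betti coordinates is torsion [Ma]; see also [CMZ]. After shrinking $B$, we may thus assume that $\beta$ is a diffeomorphism near $\overline B$.

Let $\gamma$ be the Betti map of the given disc. For large $n$, the map $\beta-\gamma/n$ is a local diffeomorphism on $B$, and its image contains a disc independent of $n$. It therefore takes a value in $\frac1n\mathbb Z^2$. At such a point, the given disc crosses the $n$-th multiple of $\Sigma$ in the Mordell–Weil group.

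For the last statement, no curve lies in a fibre of both fibrations. ∎

Fix one of the fibrations, $\pi$, and a nodal fibre $N$. Let $R_1$ be the zero section and $R_2$ a generator of the Mordell–Weil group. The classes
$$F_0=N,\qquad F_1=N+R_1,\qquad F_2=N+R_2$$
form a basis of $M$, with $F_i^2=0$ and $F_i\cdot F_j>0$ for $i\neq j$. Use this basis to identify $M$ with $\mathbb Z^3$, equipped with the maximum norm. Let $M^+$ be the set of non-zero elements with non-negative coordinates.

Define a surjective real-linear map $\ell:M_{\mathbb R}\to\mathbb F$ by giving its values on the basis:
$$(1,\,i,\,-\sqrt2-i\sqrt3)\ \text{ if }\mathbb F=\mathbb C,\qquad(1,\,\sqrt2,\,-\sqrt3)\ \text{ if }\mathbb F=\mathbb R .$$
It is injective on $M$. Fix $h\in\ker\ell$ with all coordinates greater than $1$.

## 4. Moving $X$ close to the model

Let $\mathcal Q\subset W$ be the boundary of the positive cone, without $0$. For $\eta\in\mathcal Q$, let $\mathcal U_\eta\subset G$ be the unipotent group of transformations
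$$E_a(x)=x+(x\cdot\eta)a-(x\cdot a)\eta-\tfrac12a^2(x\cdot\eta)\eta .$$
Here $a$ ranges over a complement of $\mathbb R\eta$ in $\eta^\perp\cap W$. This complement is negative definite. The group $\mathcal U_\eta$ fixes $[\Omega]$.

We use Ratner's orbit closure theorem [Ra] in the arithmetic form of Shah [Sha, Proposition 3.2]: *the closure of $\Gamma\mathcal U_\eta$ in $G$ is $\Gamma\,\mathbf L(\mathbb R)^0$, where $\mathbf L$ is the smallest algebraic $\mathbb Q$-subgroup of $\mathrm{SO}(V)$ containing $\mathcal U_\eta$.*

**Lemma 4.1.** *For a dense set of $\eta\in\mathcal Q$, the set $\Gamma\mathcal U_\eta$ is dense in $G$.*

*Proof.* We first show that a rational Lie subalgebra $\mathfrak m\subset\mathfrak{so}(V_{\mathbb R})$ containing $\mathfrak{so}(W)$ is the whole algebra. Put $P'=P\cap V_{\mathbb R}$. The isotypic decomposition under $\mathfrak{so}(W)$ is
$$\mathfrak{so}(V_{\mathbb R})=\mathfrak{so}(W)\oplus(W\otimes P')\oplus\mathfrak{so}(P').$$
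Hence $\mathfrak m=\mathfrak{so}(W)\oplus(W\otimes Q)\oplus\mathfrak z$ for some $Q\subset P'$ and $\mathfrak z\subset\mathfrak{so}(P')$. Since $\dim\mathfrak z\le1$, we get $[\mathfrak m,\mathfrak m]=\mathfrak{so}(W\oplus Q)$. The common kernel of this algebra on $V_{\mathbb R}$ is the orthogonal complement of $Q$ in $P'$, and it is rational. As $P\cap V=0$, it is zero. So $Q=P'$, proving the claim.

Now let $\mathfrak m$ be a proper rational subalgebra. The set of $\eta$ with $\operatorname{Lie}\mathcal U_\eta\subset\mathfrak m$ is a real-analytic subset of the connected manifold $\mathcal Q$. The algebras $\operatorname{Lie}\mathcal U_\eta$ span a non-zero ideal of the simple algebra $\mathfrak{so}(W)$, hence all of it. So this subset is proper, and therefore nowhere dense. There are countably many $\mathfrak m$. Baire's theorem and the theorem of Ratner and Shah finish the proof. ∎

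Fix an ample class $H$. Since $\rho(X)\le19$, there is $\xi\in W$ orthogonal to $\operatorname{Pic}X$ with $\xi^2=-H^2$. Call $\eta\in\mathcal Q$ *admissible* if:

- $\Gamma\mathcal U_\eta$ is dense in $G$;
- the orthogonal projection of $\eta$ to $(\operatorname{Pic}X)_{\mathbb R}$ is ample;
- $\eta\cdot\xi\ne0$.

**Lemma 4.2.** *There are admissible classes $\eta_1,\dots,\eta_k$ generating a convex cone whose interior in $W$ contains $H$.*

*Proof.* Admissible classes are dense in $\mathcal Q$ near $H+\xi$ and near $H-\xi$. Suppose $H$ is not interior to the convex cone they generate. Then some non-zero $\lambda\in W$ is non-negative on all of them and satisfies $\lambda\cdot H\le0$. It follows that $\lambda\cdot(H\pm\xi)=0$, and that both points $H\pm\xi$ are local minima of $\lambda$ on $\mathcal Q$. So $\lambda$ is proportional to both, which is impossible. Finally, an interior point of the cone is interior to the cone on finitely many of the generators. ∎

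**Proposition 4.3.** *Let $\eta$ be admissible. There are points $s_n\to o$ and isomorphisms $\iota_n:X\to Y_{s_n}$ with $\iota_n^*\Omega_{s_n}=\Omega$, such that the maps $p_n=p_{s_n}|_{M_{\mathbb R}}$ have the following properties.*

1. *$np_n\to\ell$.*
2. *There are $h_n\in\ker p_n$ with $h_n\to h$, such that the rays through $\iota_n^*h_n\in W$ converge to the ray through $\eta$.*
3. *For large $n$, the map $p_n$ has no zero on $M^+$.*

*Proof.* The map $\mathcal D\to\operatorname{Hom}(M,\mathbb F)$ given by pairing with $s$ vanishes at $o$. It is a submersion there, because $T_o\mathcal D$ contains $M\otimes\mathbb F$. The orbit map $G\to\mathcal D$ is also a submersion. For compact $C\subset\mathcal U_\eta$, the set $\Gamma C$ is closed and nowhere dense in $G$. By density of $\Gamma\mathcal U_\eta$, we can therefore choose
$$g_n=\gamma_nE_{a_n}\longrightarrow g,\qquad\gamma_n\in\Gamma,\quad a_n^2\to-\infty,$$
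so that (1) holds for $s_n=g_n[\Omega]=\gamma_n[\Omega]$.

We record the following consequence.

$(*)$ *Suppose $x_n\in H^{1,1}(Y_{s_n},\mathbb R)$ converges, along a subsequence, to a class $x$ in the open positive cone of $Y$. Then the rays through $\gamma_n^{-1}x_n$ converge along that subsequence to the ray through $\eta$.*

Indeed, $\gamma_n^{-1}x_n=E_{a_n}(g_n^{-1}x_n)$. After division by $-a_n^2/2$, this tends to $(g^{-1}x\cdot\eta)\,\eta$, and $g^{-1}x\cdot\eta>0$.

Apply $(*)$ to Kähler classes $x_n$ converging to a Kähler class of $Y$. For large $n$, the class $\gamma_n^{-1}x_n\in W$ has positive square and ample projection to $(\operatorname{Pic}X)_{\mathbb R}$. It thus lies in the positive cone and is positive on every curve, so it is Kähler. By the global Torelli theorem, the Hodge isometry $\gamma_n^{-1}$ equals $\iota_n^*$ for an isomorphism $\iota_n$.

Since $\ell$ is onto $\mathbb F$, statement (1) gives $h_n\in\ker p_n$ converging to $h$. The class $h$ lies in the open positive cone, so $(*)$ gives (2).

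Suppose $p_n(c_n)=0$ with $c_n\in M^+$ for infinitely many $n$. A subsequence of $c_n/\|c_n\|$ converges to a non-zero $c\in\ker\ell$ with non-negative coordinates. Since $\ell(F_i)\neq0$, at least two coordinates are positive, so $c$ lies in the open positive cone. By $(*)$, the rays through $\iota_n^*c_n$ converge to that through $\eta$. But $\iota_n^*c_n\in\operatorname{Pic}X$ is orthogonal to $\xi$, and $\eta$ is not. This proves (3). ∎

## 5. Construction of the curves

Write $p(c)=\int_c\Omega$ for classes on $X$. A *cross* in $X$ is a pair of holomorphic discs, each defined near the closed unit disc, that cross at their centres.

### 5.1. Blocks

Suppose we are given an admissible class $\eta$, an open cone $\mathcal V\subset W$ containing it, and finitely many crosses. We construct a collection of trees, which we call a *block*. Start with the sequence of Proposition 4.3.

**Step 1: a rational curve for each cross.** Fix a Hermitian metric on the total space of the family. Since $\iota_n^*\Omega_{s_n}=\Omega$, the images under $d\iota_n$ of the two tangent vectors of a cross cannot both tend to zero. Passing to a subsequence, one of the two discs, composed with $\iota_n$, gives maps $f_n$ with $\|f_n'(0)\|\ge c_0>0$.

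We apply Brody's reparametrisation. Let $z_n$ maximise $(1-|z|)\|f_n'(z)\|$ on the unit disc. The maps
$$z\longmapsto f_n\Big(z_n+\frac{c_0\,z}{2\|f_n'(z_n)\|}\Big),\qquad|z|<1,$$
have derivative of norm at most $c_0$ everywhere and exactly $c_0/2$ at $0$. A subsequence converges to a non-constant holomorphic disc in $Y$. By Lemma 3.2, this limit crosses a smooth rational curve $R$ at a point $q$.

Do this for each cross in turn. From now on, $n$ runs through the resulting subsequence.

**Step 2: the head.** The curves $R$ are not contained in fibres of $\pi$. By Lemma 3.2, each is crossed by a section $\Sigma$ of $\pi$ at a point outside $N\cup\{q\}$. The same lemma gives two sections $\Sigma',\Sigma''$ of $\pi$ that cross at a point $q_0\notin N$.

Form a *string* of copies of the normalisation of $N$, joining the second branch at the node of each copy to the first branch at the node of the next. Every section crosses $N$ at a smooth point, so it can be attached to any copy. Attach the following to distinct copies:

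- for each cross, the section $\Sigma$, with the curve $R$ attached to $\Sigma$;
- two copies of $\Sigma'$ and two copies of $\Sigma''$.

This finite tree is the *head*. Let $\beta\in M$ be its class. Give each vertex $R$ a free port centred at $q$, called an *inlet*. Give each of the four vertices $\Sigma',\Sigma''$ a free port centred at $q_0$, called an *outlet*. The outlets form two disjoint crossing pairs.

**Step 3: tails.** A *path* in $M$ starts at $0$ and has steps among $F_0,F_1,F_2$. Given a path, continue the string with one copy of $N$ for each step. If the step is $F_1$ or $F_2$, attach $R_1$ or $R_2$ respectively to that copy. The added part is the *tail*.

All the resulting trees use one finite set of pieces and junctions, independent of $n$. Let $\varepsilon$ be the corresponding constant of Proposition 2.3.

We may assume that all coordinates of $h_n$ exceed $1$. Choose an infinite path through all the points $\lfloor th_n\rfloor$, $t\ge0$, and let $T^\infty$ be its tree.

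Suppose $c\in M$ and $\|c-th_n\|\le1$ with $t$ large. Put $t'=t-\|\beta\|-1$. Then $\lfloor t'h_n\rfloor\le c-\beta$ in each coordinate. Follow the infinite path to $\lfloor t'h_n\rfloor$, and continue by any path to $c-\beta$. This defines a finite tree $T(c)$ of class $c$. As $t\to\infty$, it agrees with $T^\infty$ on larger and larger neighbourhoods of the head. All these paths stay within a distance of $\mathbb Rh_n$ that is bounded independently of $n$, $c$ and $t$.

Each edge $e$ of one of these trees has an *outer side*, containing the far end of the tail's string, and a finite *inner side*. Let $\sigma(e)$ be the class of the inner side. There are two kinds of edges.

- **(a)** If $e$ lies in the head or attaches a section in the tail, then $\sigma(e)$ belongs to a finite set of non-zero classes that is independent of $n$.
- **(b)** Otherwise, $\sigma(e)$ is $\beta$ plus a point of the path. In a finite tree, the outer side of $e$ has class in $M^+$.

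Since $p_n(h_n)=0$ and $p_n\to0$, the numbers $p_n(\sigma(e))$ tend to zero uniformly over all these trees and edges.

On $T^\infty$, use the following data: $s=s_n$, the value $\tau_a=p_n(\sigma(e))$ at the inner port of each edge $e$, and $\varphi_a=0$ at the free ports. For large $n$, Proposition 2.3 gives a solution $b^\infty$, and $\sup\|b_a^\infty\|\to0$ as $n\to\infty$.

**Step 4: fixing $n$.** By the preceding steps and Proposition 4.3, we can fix $n$ so large that the following hold.

- **(B1)** $|s_n-o|\le\varepsilon$, and $|p_n(\sigma(e))|\le\varepsilon/2$ for all the trees and edges above.
- **(B2)** $p_n$ has no zero on $M^+$ or on the finite set in (a).
- **(B3)** $\iota_n^*h_n\in\mathcal V$.
- **(B4)** The graph of $b^\infty$ at each inlet crosses the image under $\iota_n$ of a disc of the corresponding cross, at a point with $|x|<1$.
- **(B5)** The graphs of $b^\infty$ at each pair of outlets cross at a point with $|x|<1$ in both charts.

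The last two conditions hold because crossings persist under small perturbations.

Now identify $X$ with $Y_{s_n}$ through $\iota_n$. Then $M$ becomes a sublattice of $H^2(X,\mathbb Z)$, the map $p_n$ becomes the restriction of $p$, and all charts become Darboux charts for $\Omega$. We call $h_n\in\mathcal V$ the *direction* of the block. By (B5), the block supplies two new crosses in $X$, made of small discs in the parts $|x|<1$ of its outlet graphs.

### 5.2. A chain of blocks

Take $\eta_1,\dots,\eta_k$ from Lemma 4.2, ordered so that those with $\eta_j\cdot\xi>0$ come first. Choose small open cones $\mathcal V_j\ni\eta_j$ on which pairing with $\xi$ has constant sign. We also require that, for any choice of one vector from each $\mathcal V_j$, the class $H$ is interior to the cone generated by these vectors.

Construct block $1$ from $\eta_1$, $\mathcal V_1$ and one cross inside each $O_i$. Inductively, construct block $j+1$ from $\eta_{j+1}$, $\mathcal V_{j+1}$ and the two crosses supplied by block $j$.

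By (B4), there are two crossings between outlet graphs of block $j$ and inlet graphs of block $j+1$. They involve four distinct ports. Call one the $j$-th *link* and the other the $j$-th *spare crossing*. The spare crossings will be used only in §6.

Let $M_j\subset H^2(X,\mathbb Z)$ be the copy of $M$ belonging to block $j$. By the choice of the cones,
$$H=H_1+\dots+H_k,$$
where $H_j\in(M_j)_{\mathbb R}\cap W$ is a positive multiple of the direction of block $j$. The $H_j$ span $W$. The numbers $H_j\cdot\xi$ are first positive and then negative, and they sum to zero. Hence
$$(H_1+\dots+H_j)\cdot\xi>0\qquad(1\le j<k). \tag{5.1}$$

The blocks are now fixed. Implied constants below may depend on them.

### 5.3. Integral classes

Consider the lattice
$$\mathcal L=\Big\{(m,c_1,\dots,c_k)\in\mathbb Z\oplus M_1\oplus\dots\oplus M_k:\ \sum c_j=mH\Big\}.$$
Its defining equations are rational, so $\mathcal L_{\mathbb R}$ contains $(1,H_1,\dots,H_k)$. The multiples of a point of the compact torus $\mathcal L_{\mathbb R}/\mathcal L$ return to any neighbourhood of $0$ with bounded gaps.

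Thus, for each $0<\delta<1$, there is an infinite set of positive integers $m$, with bounded gaps, for which there are $c_j\in M_j$ satisfying
$$c_1+\dots+c_k=mH,\qquad\|c_j-mH_j\|\le\delta . \tag{5.2}$$
Put $\theta_j=p(c_1+\dots+c_j)$. Since $p(H_j)=0$, we have $\theta_j=O(\delta)$.

For large $m$ and $1\le j<k$, we also have $\theta_j\neq0$. Otherwise $c_1+\dots+c_j$ would lie in $\operatorname{Pic}X$ and so be orthogonal to $\xi$, contradicting (5.1).

### 5.4. Proof of Theorem B

Take $\delta$ small, and then $m$ large satisfying (5.2). Let $T_j$ be the tree $T(c_j)$ of block $j$. Join $T_j$ to $T_{j+1}$ by an edge between the two ports of the $j$-th link. This gives a finite tree $T$ of class $mH$.

For a port $a$ used by an edge of $T$, let $\tau_a$ be the period of the side of that edge containing $a$. Since $p(mH)=0$, we have $\tau_{\bar a}=-\tau_a$, and every vertex is balanced.

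At the $j$-th link, $\tau_a=\pm\theta_j$. At the inner port of an edge $e$ of $T_j$,
$$\tau_a=p(\sigma(e))+O(\delta), \tag{5.3}$$
because the other trees can contribute only $\theta_{j-1}$ and $-\theta_j$. By (B1), these numbers satisfy the size bound of Proposition 2.3 for block $j$.

All the $\tau_a$ are non-zero. For the links this was shown in §5.3. For edges of kind (a) it follows from (B2) and (5.3), since $\delta$ is small. For edges of kind (b), the outer side in $T$ has class in $M^+$, so (B2) applies.

It remains to solve the matching equations at the links. Let $J$ be the set of the $2(k-1)$ link ports. At each link, apply Lemma 2.2 to the constant family $X$ and the two crossing graphs of $b^\infty$. Choose $r_1>0$, independent of $m$ and $\delta$, such that (2.2) holds for small $\tau$ on the ball
$$\mathbb B=\{(b_a)_{a\in J}:\|b_a-b_a^\infty\|\le r_1\}.$$

Given $b\in\mathbb B$, put $\varphi_a=\Phi_a(b_a,b_{\bar a},\tau_a)$ for $a\in J$. These functions have norm $O(\delta)$, and their Lipschitz constants in $b$ are $O(\delta)$. Solve (2.3) on each $T_j$, with these functions at its link ports and zero at its other free ports. Let $b^*$ be the values of the solutions at $J$.

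Compare $T_j$ with the infinite tree of its block. Proposition 2.3(2) and (5.3) give
$$\|b_a^*-b_a^\infty\|=O\big(\delta+2^{-d(m)}\big),\qquad\text{where }d(m)\to\infty\text{ as }m\to\infty. \tag{5.4}$$
The same estimate holds for the solutions at all ports of the heads. Proposition 2.3(2) with $d=\infty$ shows that $b\mapsto b^*$ has Lipschitz constant $O(\delta)$. For small $\delta$ and large $m$, this map is therefore a contraction of $\mathbb B$.

At its fixed point, the matching equations hold on all of $T$. The assembly of §2 gives a holomorphic immersion
$$\nu:\mathbb P^1\longrightarrow X\qquad\text{of class }mH.$$
Its image is a rational curve $C$. The induced map from $\mathbb P^1$ to the normalisation of $C$ is unramified, hence an isomorphism. Thus $C\in|mH|$.

Finally, $C$ contains the graphs at the inlets of block $1$. By (B4) and (5.4), it meets every $O_i$. Fixing one sufficiently small $\delta$, we obtain such a curve for all large $m$ in a set with bounded gaps. ∎

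### 5.5. Proof of Theorem A

By Theorem B, only the case $\rho(X)=20$ remains. By [SI] and [Shi], there is then a dominant rational map to $X$ from the Kummer surface of a product $E_1\times E_2$ of isogenous elliptic curves.

Let $\lambda:E_1\to E_2$ be an isogeny. Any non-empty open subset of $E_1\times E_2$ meets the graph of $n\lambda$ for all large $n$. This graph is invariant under $-1$, with quotient $\mathbb P^1$. Apply this to the preimages of the $O_i$ in the domain of definition of $E_1\times E_2\dashrightarrow X$. After enlarging the list we may assume that two of the $O_i$ are disjoint, so the graph is not contracted. Its image is the required rational curve. ∎

## 6. Proof of Theorem C

Let $X$ be a projective K3 surface, and let $\mathcal R\subset H^{1,1}(X,\mathbb R)$ be the real span of the regulators. A curve $D$ with the constant function $2$ has regulator $(\log2)[D]$, so $\mathcal R$ contains $\operatorname{Pic}X$. This settles the case $\rho=20$.

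Assume $\rho\le19$ and use the construction of §5. The classes $H_1,\dots,H_k$ span $W$, and their sum lies in $\mathcal R$. It therefore suffices to prove
$$H_{j+1}+\dots+H_k\in\mathcal R\qquad(1\le j<k). \tag{6.1}$$

Fix $j$, and take a sequence of the immersions $\nu$ with $\delta\to0$ and $m\to\infty$. All estimates below are uniform along this sequence.

**The cycle.** By (5.4), the $j$-th spare crossing persists. It gives distinct points $q,q'\in\mathbb P^1$ with $\nu(q)=\nu(q')$. They lie in the parts $|x|<1$ of free ports of $T_j$ and $T_{j+1}$ respectively. Let $\zeta$ be a coordinate on $\mathbb P^1$ with divisor $q-q'$. Then $(C,\zeta)$ defines a class in $\mathrm{CH}^2(X,1)$. Put $u=\log|\zeta|$.

**Oscillation on the heads.** Let $Z\subset\mathbb P^1$ be the compact connected surface corresponding to the head of $T_j$. Its boundary consists of the circles $|x|=3/2$ at all ports not joined within that head. Define $Z'$ likewise for $T_{j+1}$.

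At the ports of these heads, the functions $b_a$ and $\varphi_a$ converge. By (B2) and (5.3), the fluxes of the edges inside the heads have non-zero limits. Lemmas 2.1 and 2.2 show that $Z$ and $Z'$, with collars, converge in $C^1$ as immersed holomorphic curves. They are therefore covered by a bounded number of sets $\jmath(\Delta_{1/2})$, where each $\jmath:\Delta_1\to\mathbb P^1\setminus\{q,q'\}$ is a conformal embedding.

The function $\zeta\circ\jmath$ is univalent and omits $0$. By Koebe's one-quarter theorem, its logarithmic derivative is bounded on $\Delta_{1/2}$ by an absolute constant. Hence $u$ has bounded oscillation on $Z$ and on $Z'$. After rescaling $\zeta$,
$$u=O(1)\ \text{ on }Z,\qquad u=\lambda+O(1)\ \text{ on }Z',$$
for a real number $\lambda$ depending on the curve.

**The rest of the curve.** The complement of $Z\cup Z'$ consists of an annulus $\mathcal A$, lying in the neck of the $j$-th link, and of discs attached to $Z$ or $Z'$. Let $D\supset Z$ and $D'\supset Z'$ be the two components of $\mathbb P^1\setminus\mathcal A$.

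The maximum principle gives $u=O(1)$ on $D$ and $u=\lambda+O(1)$ on $D'$, except on the two port discs containing $q$ and $q'$. On those discs it gives
$$u=\log|x-x(q)|+O(1)\qquad\text{and}\qquad u=\lambda-\log|x-x(q')|+O(1).$$
The logarithmic terms have bounded integrals.

On $\mathcal A$ we have $|u|\le|\lambda|+O(1)$. This annulus separates the zero of $\zeta$ from its pole. Since $\theta_j\to0$, its modulus tends to infinity by Lemma 2.2(2). Therefore $|\lambda|\to\infty$.

**The regulator.** Let $\omega$ be a closed real $(1,1)$-form. The curve has area $O(m)$, and $\mathcal A$ has bounded area. Closing $D'$ by a disc of bounded area in the link chart gives a cycle of class $c_{j+1}+\dots+c_k$. Using (5.2), we obtain
$$\begin{aligned}\int_{\mathbb P^1}u\,\nu^*\omega&=\lambda\int_{D'}\nu^*\omega+O(m)+O(|\lambda|)\\&=m\lambda\,(H_{j+1}+\dots+H_k)\cdot[\omega]+O(m)+O(|\lambda|).\end{aligned}$$
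After division by $m\lambda$, the regulators of the cycles $(C,\zeta)$ thus converge to $H_{j+1}+\dots+H_k$. The finite-dimensional subspace $\mathcal R$ is closed, so (6.1) follows.

**Fields of definition.** Suppose $X$ is defined over $\overline{\mathbb Q}$. Rational curves on $X$ do not move, so $C$ is defined over $\overline{\mathbb Q}$. So are $q$ and $q'$, which lie over a singular point of $C$. A constant multiple of $\zeta$ is therefore defined over $\overline{\mathbb Q}$. Rescaling $\zeta$ changes the regulator by a real multiple of $H$, which already lies in the span of regulators of cycles over $\overline{\mathbb Q}$.

**Abelian surfaces.** Let $X$ be an abelian surface and $\widetilde X$ its blow-up at the sixteen 2-torsion points. Pull-back along $\widetilde X\to\operatorname{Km}(X)$, followed by push-forward to $X$, commutes with the regulator. It maps $H^{1,1}(\operatorname{Km}(X),\mathbb R)$ onto $H^{1,1}(X,\mathbb R)$. These maps are defined over $\overline{\mathbb Q}$ if $X$ is. The theorem for $X$ thus follows from the K3 case. ∎
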